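\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{transfer}{Transfer Theorem}
\newtheorem*{corollary*}{Corollary}

\DeclareMathOperator{\Out}{\mathsf{Out}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Inn}{\mathsf{Inn}}
\DeclareMathOperator{\Hol}{\mathsf{Hol}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathbb Y}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\Obar}{\overline{\mathcal O}}
\newcommand{\wh}{\widehat}

\title{Hyperbolic quotients and bounded cohomology\\ of subgroups of $\Out(G)$ for hyperbolic groups $G$}
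\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a word hyperbolic group, for example $F_n$. We prove that every subgroup $\Gamma<\Out(G)$ either is virtually abelian or has infinite dimensional $H^k_b(\Gamma;\R)$ in every degree $k\ge2$. In the second case a finite index subgroup of $\Gamma$ maps onto an acylindrically hyperbolic group. The subgroup $\Gamma$ need not be finitely generated, and $G$ may have torsion.
\end{abstract}

\section{Introduction}

Since Brooks' work on free groups \cite{Brooks}, actions on hyperbolic spaces have been a principal source of bounded cohomology classes. Bestvina and Fujiwara \cite{BFu} used them to show that a subgroup of a mapping class group either is virtually abelian or has infinite dimensional $H^2_b$. Their WPD condition led to the class of acylindrically hyperbolic groups \cite{DGO,Osin}. In such a group, bounded classes of any degree $\ge2$ extend from suitable free subgroups \cite{FPS}. Monod and Zhou \cite{MZ} have recently proved that $H^k_b(F_2;\R)$ is infinite dimensional for all $k\ge2$.

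For subgroups of $\Out(F_n)$, Bestvina and Feighn \cite{BFe} proved the $H^2_b$-alternative in the presence of a fully irreducible element. Handel and Mosher \cite{HM1,HM2} proved it for all finitely generated subgroups: such a subgroup is virtually abelian, or its $H^2_b$ contains a copy of $\ell^1$. Guirardel and Horbez have announced that every subgroup of $\Out(F_n)$ which is not virtually abelian has a finite index subgroup with an acylindrically hyperbolic quotient \cite{GH3}. For torsion free hyperbolic $G$, Horbez \cite{Ho2} proved the Tits alternative for $\Out(G)$.

Our main theorem treats all subgroups, all degrees, and all hyperbolic groups.

\begin{theoremA}
Let $G$ be a hyperbolic group, and let $\Gamma$ be any subgroup of $\Out(G)$ or of $\Aut(G)$. Either $\Gamma$ is finitely generated and virtually abelian, or all of the following hold.
\begin{enumerate}
\item A finite index subgroup of $\Gamma$ maps onto an acylindrically hyperbolic group.
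\item There is a rank $2$ free subgroup $F<\Gamma$ such that the restriction map $H^k_b(\Gamma;\R)\to H^k_b(F;\R)$ is onto for every $k\ge2$.
\item $H^k_b(\Gamma;\R)$ is infinite dimensional for every $k\ge2$, and $H^2_b(\Gamma;\R)$ contains a copy of $\ell^1$.
\end{enumerate}
\end{theoremA}

For $G=F_n$, item (1) is the statement announced in \cite{GH3}. We have not seen a written proof of it, and we claim no priority for that case. Item (3) follows from (2) and the corresponding facts for $F_2$; the preprint \cite{MZ} is needed only here, and only for $k\ge4$.

Our proof handles torsion directly. One should not expect to remove it by passing to a finite index subgroup: a hyperbolic group that is not residually finite has been announced \cite{OAI}, and by \cite{KW} this yields one that is not virtually torsion free. The theorem does not extend to toral relatively hyperbolic groups, because $SL(3,\Z)<\Out(\Z^3*\Z)$.

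Theorem A is deduced from three results, which we now state.

\smallskip\textbf{Local rigidity.} Consider an action of a group $\Gamma$ on a hyperbolic graph $X$ with base point $o$, and points $\xi\ne\eta$ of $\partial X$. A sequence $\psi_i\in\Gamma$ \emph{almost fixes} $(\xi,\eta)$ if $d(o,\psi_io)$ is bounded, $\psi_i\xi\to\xi$, and $\psi_i\eta\to\eta$. The action is \emph{locally rigid} if, for every pair $\xi\ne\eta$, every such sequence fixes $\xi$ and $\eta$ for all large $i$. The terminology of free products is reviewed in Section~\ref{SecFree}.

\begin{theoremB}
Let $(G,\F)$ be a nonsporadic free product, with $G$ finitely generated and equationally Noetherian, and let $\FF$ be its free factor graph.
\begin{enumerate}
\item The action of $\Out(G,\F)$ on $\FF$ is locally rigid. In particular every fully irreducible element is WWPD.
\item Every subgroup of $\Out(G,\F)$ whose action on $\FF$ is nonelementary has an acylindrically hyperbolic quotient.
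\end{enumerate}
\end{theoremB}

In contrast with the WWPD Construction Theorem of \cite{HM1}, nothing is assumed about restrictions to the factors in $\F$.

\smallskip\textbf{Groups of automorphisms.} For $\Gamma<\Aut(G)$ put $J(\Gamma)=\{g\in G\mid\ad_g\in\Gamma\}$. An action on a simplicial tree is \emph{almost acylindrical} if, for some $\kappa$, all segments of length $\kappa$ have finite stabilizer. Translation length is written $\|\cdot\|$. The \emph{cancellation constant} of a map $h$ between trees is the supremum of $d(h(y),[h(x),h(z)])$ over all $x,z$ and $y\in[x,z]$.

\begin{theoremC}
Let a hyperbolic group $G$ act almost acylindrically on a simplicial tree $S$, and let $\Gamma<\Aut(G)$ be such that $J(\Gamma)$ is nonelementary. Suppose there are $g\in J(\Gamma)$ and $C\ge0$ such that, for each $\gamma\in\Gamma$, the element $\gamma(g)$ is loxodromic and some $\gamma$-equivariant map $S\to S$ has cancellation constant at most $C\|\gamma(g)\|$. Then $\Gamma$ has an acylindrically hyperbolic quotient.
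\end{theoremC}

\textbf{Finite index overgroups.} A bounded class on a finite index subgroup need not extend to the whole group. In degree $2$ this difficulty is met in \cite{BFu}, and by the Global WWPD Theorem used in \cite{HM1}. The following statement deals with all degrees.

\begin{transfer}
If a finite index subgroup of a countable group $\Gamma$ has an acylindrically hyperbolic quotient, then $\Gamma$ has a rank $2$ free subgroup $F$ such that $H^k_b(\Gamma;\R)\to H^k_b(F;\R)$ is onto for every $k\ge2$.
\end{transfer}

\subsection*{Methods of proof}

The proof of Theorem B(1) takes its outline from the WWPD construction of Handel and Mosher: bound Lipschitz constants, use recurrence along a leaf, and reduce infinitely many conditions to finitely many. We replace their well functions by the unique duality theorem of Guirardel and Horbez \cite{GH1}. Their hypothesis on restrictions is used in the last step, where we instead regard the conditions as equations over $G$ and apply the Noetherian property. The resulting argument works at every pair of boundary points, so that a Baire category argument gives Theorem B(2).

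Theorem C adapts the ``persistence of long intersections'' of Genevois and Horbez \cite{GeH}. Their assumption that $g$ has virtually cyclic stabilizer is avoided by passing to a quotient, again with the Noetherian property. The Transfer Theorem uses Dehn filling to find a quotient with as little symmetry as possible.

\subsection*{Application to homomorphisms}

\begin{corollary*}
Let $\Lambda$ be a countable group. Suppose that $\Lambda$ is not SQ-universal, or that $H^k_b(\Lambda;\R)$ is finite dimensional for some $k\ge2$. Then for every hyperbolic group $G$, every homomorphism $\Lambda\to\Out(G)$ has virtually abelian image.
\end{corollary*}

\begin{proof}
Otherwise a finite index subgroup of $\Lambda$ has an acylindrically hyperbolic quotient. Then $\Lambda$ is SQ-universal by \cite{DGO,Neumann}, and each $H^k_b(\Lambda;\R)$, $k\ge2$, is infinite dimensional by the Transfer Theorem and \cite{MZ}.
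\end{proof}

\subsection*{Outline of the logic}

Section~\ref{SecReduce} deduces Theorem A from the other three theorems and from one estimate, Proposition~\ref{PropGrowth}. Section~\ref{SecB} proves that estimate and Theorem B. Section~\ref{SecC} proves Theorem C, and Section~\ref{SecTransfer} proves the Transfer Theorem. The last three sections do not depend on one another or on Section~\ref{SecReduce}.

\tableofcontents

\section{Background material}

From now on, \emph{virtually abelian} means finitely generated and virtually abelian. This property is preserved by extensions with finite kernel.

\subsection{Hyperbolic actions and thin groups}

An action on a hyperbolic graph $X$ is \emph{nonelementary} if it has two independent loxodromic elements. Its limit set $\Lambda\subset\partial X$ is then completely metrizable and has no isolated points, and the repeller--attractor pairs of loxodromic elements are dense in $\Lambda\times\Lambda$ \cite{DSU}. A loxodromic element $\phi$ is \emph{WWPD} if the orbit of its repeller--attractor pair is discrete. It is \emph{WPD} if for each $r$ there is $N$ such that only finitely many elements move both $o$ and $\phi^No$ by at most $r$.

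We use the following from \cite{Osin,DGO}. A group is acylindrically hyperbolic if and only if it is not virtually cyclic and has an action with a loxodromic WPD element, if and only if it has a proper infinite hyperbolically embedded subgroup. Such a group $Q$ has a largest finite normal subgroup $K(Q)$. The quotient $Q/K(Q)$, the finite index subgroups of $Q$, and its infinite normal subgroups are all acylindrically hyperbolic. If $K(Q)=1$, nontrivial normal subgroups have trivial centralizer.

Call a group \emph{thin} if none of its finite index subgroups has an acylindrically hyperbolic quotient. Thinness passes to quotients and to finite index subgroups. It also passes to extensions with amenable kernel, since an amenable normal subgroup of an acylindrically hyperbolic group is finite.

A group \emph{satisfies the alternative} if all its thin subgroups are virtually abelian. This property passes to subgroups, finite products and finite index overgroups, and in both directions along epimorphisms with finite kernel. Mapping class groups of orientable surfaces of finite type satisfy the alternative, by \cite{Ivanov,BFu}; see \cite[Section 8]{DGO}.

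\subsection{Hyperbolic groups}

Let $G$ be hyperbolic. A subgroup is \emph{elementary} if it is finite or two-ended. Elementary groups have finite outer automorphism groups. Nonelementary subgroups of $G$ are acylindrically hyperbolic and have finite centralizers. An infinite quasiconvex subgroup has finite index in its normalizer. A minimal $G$-tree with quasiconvex edge groups has quasiconvex vertex groups, and it is almost acylindrical because quasiconvex subgroups have finite height \cite{GMRS}.

Hyperbolic groups are equationally Noetherian \cite{Sela,RW}. For any finitely generated, equationally Noetherian $G$, taking the images of the generators as unknowns gives:

\begin{fact}\label{FactNoeth}
Every system of conditions $\Psi(g_j)=u_j$ on an endomorphism $\Psi$ of $G$, with $g_j,u_j\in G$, is equivalent to a finite subsystem.
\end{fact}

\subsection{Free products}\label{SecFree}

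Let $G=G_1*\cdots*G_p*F_r$ be countable, with each $G_j$ nontrivial, and let $\F=\{[G_1],\dots,[G_p]\}$. The subgroup $\Out(G,\F)$ consists of the outer automorphisms fixing each $[G_j]$. The pair $(G,\F)$ is \emph{nonsporadic} if $p+r\ge3$ or $(p,r)=(0,2)$. We assume this for the rest of the subsection.

Elements and subgroups conjugate into some $G_j$ are \emph{peripheral}. A \emph{free splitting} is a nontrivial minimal simplicial $G$-tree with trivial edge groups in which each $G_j$ is elliptic. Its nonperipheral vertex groups are \emph{proper free factors}, and it is a \emph{Grushko tree} if it has none. An element is \emph{simple} if it is nonperipheral and lies in a proper free factor.

The vertices of $\FF$ are the free splittings. Two are adjacent if they have a common refinement or a common nonperipheral elliptic element. Thus a simple conjugacy class determines a vertex of $\FF$ up to distance $1$, and we identify the two. The action of $\Out(G,\F)$ on $\FF$ is cobounded.

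Let $\Obar$ be the closure of the space of metric Grushko trees in the space of nontrivial minimal actions on $\R$-trees. Its projectivization is compact. A tree in $\Obar$ is \emph{arational} if it is not a Grushko tree, but every proper free factor acts on its minimal subtree as on a Grushko tree. An outer automorphism is \emph{fully irreducible} if it has no periodic conjugacy class of proper free factors.

\begin{fact}[{\cite[Theorems 1, 3, 5 and Sections 5, 6]{GH2}}]\label{FactFF}\
\begin{enumerate}
\item $\FF$ is hyperbolic, and its loxodromic elements are the fully irreducible ones.
\item The points of $\partial\FF$ correspond to the classes of arational trees modulo equivariant alignment preserving bijections. If a sequence of free splittings converges in $\FF$ to $\xi\in\partial\FF$, then each of its projective accumulation points in $\Obar$ is an arational tree representing $\xi$.
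\item Suppose $\Gamma<\Out(G,\F)$ has no finite orbit of conjugacy classes of proper free factors. Then $\Gamma$ is nonelementary on $\FF$ or has a finite orbit in $\partial\FF$. If $\Gamma$ is finitely generated, it contains a fully irreducible element.
\item The stabilizer of a point of $\partial\FF$ has a finite index subgroup that preserves an arational tree up to scaling, and the scaling factors form a cyclic group.
\end{enumerate}
\end{fact}

The convergence statement in (2) is given in \cite{GH2} for Grushko trees. It follows for free splittings by refining them with very short edges.

\begin{fact}[\cite{Ho1,Ho2}; see also \cite{GH1}]\label{FactArat}
An arational tree $T$ has dense orbits and trivial arc stabilizers. It is \emph{mixing}: each arc is covered by finitely many translates of any given nondegenerate arc. There are finitely many orbits of directions at branch points and at points with nontrivial stabilizer. The nontrivial point stabilizers are the conjugates of the $G_j$ and at most one conjugacy class of infinite cyclic groups.
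\end{fact}

Let $S$ be the Grushko tree, with unit edges, whose quotient has a central vertex with trivial group, $r$ loops at that vertex, and one edge leading to each $G_j$. We take $S$ as the base point $o$ of $\FF$. For $\psi\in\Out(G,\F)$ with representative $\Psi$, let $\Lip(\psi)$ be the infimal Lipschitz constant of a $\Psi$-equivariant map $S\to S$. By the bounded cancellation lemma \cite{BFH,Ho1}, the cancellation constant of such a map is at most a fixed multiple of its Lipschitz constant.

\smallskip\textbf{Lines and dual laminations.} A \emph{line} is a nondegenerate geodesic of $S$, each end of which is an end of $S$ or a vertex of infinite valence. It is \emph{finite} if both ends are vertices. We write $\ell_i\to\ell$ if each edge of $\ell$ lies in all but finitely many $\ell_i$, and each other edge lies in only finitely many. This is the space of unoriented algebraic leaves of \cite{GH1}. It is metrizable, the lines through a given edge form a compact set, and automorphisms preserving $\F$ act on it by homeomorphisms.

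The \emph{dual lamination} $L^2(T)$ of $T\in\Obar$ is the set of limits of axes in $S$ of elements whose translation lengths in $T$ tend to $0$.

\begin{fact}[\cite{GH1}]\label{FactDual}
Let $T$ be arational.
\begin{enumerate}
\item If $T_i\to T$ in $\Obar$, $\ell_i\in L^2(T_i)$ and $\ell_i\to\ell$, then $\ell\in L^2(T)$.
\item If a finite line $[v,w]$ lies in $L^2(T)$, then $G_v$ and $G_w$ fix a common point of $T$.
\item If $T'\in\Obar$ and some limit of axes of simple elements lies in $L^2(T)\cap L^2(T')$, then $T'$ is arational and represents the same point of $\partial\FF$ as $T$.
\end{enumerate}
\end{fact}

Item (2) comes from the description of $L^2(T)$ by the fibers of the Levitt--Lustig map, and item (3) is the unique duality theorem.

\section{Reducing Theorem A to Theorems B and C and the Transfer Theorem}\label{SecReduce}

By the Transfer Theorem, it suffices to prove that $\Out(G)$ and $\Aut(G)$ satisfy the alternative for every hyperbolic group $G$.

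\subsection{Groups that preserve a tree}

The idea of the first lemma is due to Guirardel and Levitt; compare \cite{Ho2} and \cite[Section 6]{GH2}. Write $\Hol(A)=A\rtimes\Aut(A)$.

\begin{lemma}\label{LemHol}
Let $G$ be a nonelementary hyperbolic group. Suppose $\Gamma<\Out(G,\F)$ preserves a free splitting $T$ with one orbit of edges, or preserves an arational tree $T$ up to a cyclic group of scaling factors. Then a finite index subgroup of $\Gamma$ embeds in the product of $\Z$ and finitely many groups $\Hol(G_x)$ with $x\in T$.
\end{lemma}

\begin{proof}
The preimage of $\Gamma$ in $\Aut(G)$ acts on $T$ by homotheties, extending the action of $G$. Call a point \emph{special} if it is a branch point or has nontrivial stabilizer. Pass to a finite index subgroup that preserves each $G$-orbit of directions at special points. Such a direction $d$ has trivial stabilizer in $G$, so each $\gamma\in\Gamma$ has a unique lift $\gamma_d$ that fixes $d$.

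At one special point $x$ of each orbit, choose representatives $d_1,\dots,d_s$ of the $G_x$-orbits of directions. Write $\gamma_{d_j}=\ad_{z_j}\circ\gamma_{d_1}$ with $z_j\in G_x$. Each map $\gamma\mapsto(z_j,\gamma_{d_1}|G_x)$ is a homomorphism to $\Hol(G_x)$. Suppose $\gamma$ is killed by all these maps and has scaling factor $1$. Then for every special point, some lift of $\gamma$ fixes all directions at that point.

Let $H$ be the isometry of $T$ given by one such lift. It fixes a nondegenerate arc $I$, which we take to be an edge in the simplicial case. Since $H$ normalizes $G$, it agrees on each translate of $I$ with an element of $G$. Every arc can therefore be cut into finitely many subarcs on each of which $H$ agrees with an element of $G$.

Let $g_1,g_2$ be the elements on the two sides of a cut point $y$. If $G_y=1$ then $g_1=g_2$, because $g_1y=g_2y$. Otherwise there is $g\in G$ such that $g^{-1}H$ fixes all directions at $y$. Then $g^{-1}g_1$ and $g^{-1}g_2$ each fix a direction, so again $g_1=g_2$. Thus $H$ agrees with a single element of $G$ on all of $T$, and $\gamma=1$.
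\end{proof}

\begin{lemma}\label{LemCyclic}
Let $G$ be a nonelementary hyperbolic group and $\Gamma<\Aut(G)$. If $J(\Gamma)$ is elementary and the image $\overline\Gamma<\Out(G)$ is virtually abelian, then $\Gamma$ is virtually abelian.
\end{lemma}

\begin{proof}
The group $\Gamma$ is virtually polycyclic. We may assume that $J(\Gamma)$ is infinite and, after passing to finite index, that $\Gamma$ fixes an element $z\in J(\Gamma)$ of infinite order. The group $\langle z\rangle$ acts freely, properly and cocompactly on $\Omega=\partial G-\{z^{\pm\infty}\}$. A partition of unity gives a continuous $f\colon\Omega\to\R$ with $f(zx)=f(x)+1$. Being amenable, $\Gamma$ preserves a probability measure $\mu$ on $\Omega/\langle z\rangle$. The formula
\[
\chi(\gamma)=\int_{\Omega/\langle z\rangle}\bigl(f(\gamma x)-f(x)\bigr)\,d\mu(x)
\]
defines a homomorphism with $\chi(\ad_z)=1$. Hence $\Gamma\to\overline\Gamma\times\R$ has finite kernel.
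\end{proof}

For the next lemma let $G$ be a nonelementary hyperbolic group with trivial center, identified with $\Inn(G)$. Let $\Gamma<\Out(G)$ have preimage $\wh\Gamma<\Aut(G)$. Suppose that $\wh\Gamma$ acts without inversions on a minimal simplicial $G$-tree $T$ with quasiconvex edge groups, and acts trivially on $T/G$. The stabilizer $\wh\Gamma_x$ of a vertex or edge is then an extension of $\Gamma$ with kernel $G_x$, which gives a homomorphism $\Gamma\to\Out(G_x)$.

\begin{lemma}\label{LemGraph}
In this situation, suppose that:
\begin{itemize}
\item[(a)] for each vertex $v$, the image of $\Gamma$ in $\Out(G_v)$ is virtually abelian;
\item[(b)] for each edge $e$ with $G_e$ finite and each endpoint $v$ of $e$, the image of $\wh\Gamma_e$ in $\Aut(G_v)$ is virtually abelian.
\end{itemize}
Then $\Gamma$ is virtually abelian.
\end{lemma}

\begin{proof}
Call a vertex or edge elementary if its stabilizer in $G$ is. The conclusion of (b) also holds when $G_e$ is two-ended and $v$ is nonelementary. Indeed the inner automorphisms in that image normalize $G_e$, so Lemma~\ref{LemCyclic} applies.

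For each elementary vertex $u$, choose equivariantly a characteristic torsion free subgroup $Z_u$ of finite index in $G_u$. Let $P_u<\wh\Gamma_u$ consist of the elements that act on $G_u$ as conjugation by an element of $Z_u$. It has finite index, and $P_u\cap G_u$ is central in $P_u$. For one elementary edge $e$ in each orbit, choose a finite index subgroup $P_e<\wh\Gamma_e$ that lies in $P_u$ for each elementary endpoint $u$, and has abelian image in $\Aut(G_v)$ for each nonelementary endpoint $v$. Let $\Gamma^0<\Gamma$ be a finite index subgroup that lies in the images of all these groups and has abelian image in each $\Out(G_v)$.

Given $a,b\in\Gamma^0$, we choose for each vertex $v$ a lift $\Theta_v$ of $[a,b]$ that is the identity on $G_v$, so that $\Theta_{gv}=g\Theta_vg^{-1}$ for $g\in G$. At nonelementary vertices any such choice will do. At an elementary vertex $u$ we take the commutator of lifts of $a,b$ to $P_u$. By centrality this does not depend on the lifts.

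For an edge $e=[v,w]$, the element $\Theta_v\Theta_w^{-1}\in G$ lies in a finite set independent of $a,b$. If $e$ is nonelementary, this holds because it centralizes $G_e$. If $e$ is one of the chosen elementary edges, let $\Theta_e$ be the commutator of lifts of $a,b$ to $P_e$. At an elementary endpoint $u$ we have $\Theta_e=\Theta_u$. At a nonelementary endpoint $v$, the element $\Theta_v\Theta_e^{-1}$ lies in the finite centralizer of $G_v$. The remaining edges follow by equivariance.

Consequently, for a fixed vertex $v$ and each generator $s$ of $G$, the element $\Theta_{sv}\Theta_v^{-1}=s\,\Theta_v(s)^{-1}$ takes only finitely many values. So $\Gamma^0$ has finitely many commutators. By Schur's theorem its commutator subgroup is finite. In particular $\Gamma$ is amenable, and it remains to see that $\Gamma$ is finitely generated.

The kernel of $\Gamma\to\prod_v\Out(G_v)$ acts on each $G_e$ through the normalizer of $G_e$ in $G$, so it has finite image in $\Out(G_e)$. It is therefore virtually contained in the group of twists of $T$. That group is the quotient of a finite product of subgroups of $G$ by a central subgroup \cite[Sections 2, 3]{Levitt}. Amenable subgroups of $G$ are elementary, so amenable groups of twists are finitely generated. Together with (a), this finishes the proof.
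\end{proof}

\subsection{The induction}

If $G$ is elementary, then $\Out(G)$, $\Aut(G)$ and $\Hol(G)$ are virtually abelian. Let $G$ be nonelementary. The map $\Hol(G)\to\Aut(G)^2$ given by $(z,\Theta)\mapsto(\Theta,\ad_z\Theta)$ has finite kernel, so the alternative for $\Aut(G)$ implies it for $\Hol(G)$. The maps induced on $\Aut$ and $\Out$ by $G\to G/K(G)$ also have finite kernels, so we may assume $K(G)=1$.

Define the \emph{complexity} of a nonelementary hyperbolic group to be the following triple $(\epsilon,M,b)$, computed after dividing by the largest finite normal subgroup and ordered lexicographically. Here $\epsilon$ is $0$ for virtually free groups and $1$ otherwise, $M$ is the largest order of a finite subgroup, and $b$ is the first $\ell^2$-Betti number. Elementary groups are given the least complexity.

If $A$ is infinite and $C$ is finite, the standard formulas for $\ell^2$-Betti numbers (see \cite{PT}) read
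\[
b(A*_CB)=b(A)+b(B)+\frac1{|C|}-\frac1{|B|},\qquad b(A*_C)=b(A)+\frac1{|C|}.
\]
So an infinite vertex group $A$ of a nontrivial splitting of $G$ over finite groups has $b(A)\le b(G)-1/(2M)$. It has smaller complexity than $G$, since if $K(A)\ne1$ then $M$ drops. Whenever we use a decrease in $b$ it is by at least $1/(2M)$, so the induction is well founded.

Assume the alternative for $\Out$, $\Aut$ and $\Hol$ of the groups of smaller complexity that occur below. If $G$ is virtually a closed surface group, restrict to a characteristic orientable surface subgroup of finite index. Up to finite kernels, both statements then follow from the alternative for mapping class groups. We exclude this case. By Stallings' theorem, three cases remain.

\smallskip\textbf{Case 1: $G$ is one-ended.} Let $T$ be the canonical JSJ tree \cite{Bowditch}, possibly a point. It is $\Aut(G)$-invariant and has two-ended edge groups. Each vertex group $G_v$ is elementary, or virtually free, or rigid. In the rigid case, the stabilizer of $v$ in $\Aut(G)$ has finite image in $\Out(G_v)$ \cite{Levitt}. In the other cases $G_v$ has smaller complexity.

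\smallskip\textbf{Case 2: $G$ splits over a finite group, and the least order $q$ of such a group is $>1$.} By accessibility there is a minimal $G$-tree $T_0$ whose edge groups have order $q$ and whose vertex groups do not split over groups of order $\le q$. Any two such trees have the same elliptic subgroups. Let $T$ be the tree of cylinders of $T_0$ for the relation of equality of edge groups. It depends only on those elliptic subgroups \cite{GL}, so it is $\Aut(G)$-invariant.

Each vertex group of $T$ is a vertex group $G_v$ of $T_0$, or the normalizer $N(C)$ of an edge group of $T_0$. Both have smaller complexity, the second because it has a nontrivial finite normal subgroup. The edge groups $G_v\cap N(C)$ are quasiconvex.

\smallskip\textbf{Case 3: $G$ splits over the trivial group.} Given a subgroup of $\Out(G)$, choose a maximal proper free factor system $\F$ among those that contain the Grushko system and are preserved by a finite index subgroup. This is possible because chains of free factor systems have bounded length. The factors in $\F$ have smaller complexity. If $(G,\F)$ is sporadic, then $G=G_1*G_2$ or $G=G_1*\Z$, and $\Out(G,\F)$ preserves the corresponding one-edge free splitting $T$. Otherwise, by maximality, the hypothesis of Fact~\ref{FactFF}(3) holds.

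\smallskip\textbf{The alternative for $\Out(G)$.} Let $\Gamma<\Out(G)$ be thin. We pass freely to finite index subgroups.

In Cases 1 and 2 we apply Lemma~\ref{LemGraph}. Hypothesis (a) holds by induction or by rigidity. Hypothesis (b) is vacuous in Case 1. It holds by induction in Case 2, because $\wh\Gamma_e$ is thin when $G_e$ is finite.

In Case 3, Lemma~\ref{LemHol} applies. This is clear if $(G,\F)$ is sporadic. Otherwise the action of $\Gamma$ on $\FF$ is elementary by Theorem B(2), and we use Fact~\ref{FactFF}(3) and (4). Each point stabilizer $G_x$ is cyclic or is a factor in $\F$. So the product in Lemma~\ref{LemHol} satisfies the alternative, and $\Gamma$ is virtually abelian.

\smallskip\textbf{The alternative for $\Aut(G)$.} Let $\Gamma<\Aut(G)$ be thin. Its image $\overline\Gamma<\Out(G)$ is now known to be virtually abelian, and we may assume it is abelian. By Lemma~\ref{LemCyclic} it suffices to show that $J=J(\Gamma)$ is elementary. Suppose not.

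In Cases 1 and 2, and in the sporadic part of Case 3, $\Gamma$ acts isometrically on the almost acylindrical $G$-tree $T$. Theorem C, with $C=0$, shows that $J$ has no loxodromic element. If $J$ fixed no vertex, each finitely generated subgroup of $J$ would fix a ray and be finite, which is impossible. So the fixed subtree of $J$ is nonempty, bounded and $\Gamma$-invariant.

After passing to finite index, $\Gamma$ fixes a vertex $v$ with $J<G_v$. Its image in $\Aut(G_v)$ is thin and contains a nonabelian free group. This contradicts the induction hypothesis unless $v$ is a rigid vertex of Case 1. For a rigid vertex, that image is virtually a nonelementary subgroup of the hyperbolic group $\Inn(G_v)$, so it is not thin.

There remains the nonsporadic part of Case 3. If $J$ is peripheral, then $\Gamma$ preserves the unique conjugate of a factor $G_j$ that contains $J$, and we reach the same contradiction. Suppose $J$ is not peripheral. By Fact~\ref{FactFF}(3), $\overline\Gamma$ contains a loxodromic element. Being abelian, $\overline\Gamma$ fixes its two fixed points $\xi,\eta\in\partial\FF$.

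The action of $J$ on the Grushko tree $S$ is nonelementary, so $J$ contains infinitely many nonperipheral elements no two of which have conjugate nontrivial powers. By Fact~\ref{FactArat}, one of them, say $g$, is loxodromic in the trees representing $\xi$ and $\eta$. Proposition~\ref{PropGrowth} and bounded cancellation show that $S$ and $g$ satisfy the hypotheses of Theorem C. So $\Gamma$ is not thin. This contradiction completes the induction. \qed

\section{Proof of Theorem B}\label{SecB}

Throughout this section $(G,\F)$ is as in Theorem B, and axes and translation lengths refer to $S$.

\subsection{Limit lines}

For $\xi\in\partial\FF$, let $L(\xi)$ be the set of limits of axes of simple elements $c_i$ such that $c_i\to\xi$ in $\FF$. It is nonempty and $G$-invariant, and $\Psi(L(\xi))=L(\psi\xi)$ whenever $\Psi$ represents $\psi\in\Out(G,\F)$. A diagonal argument gives
\begin{equation}\label{EqClosed}
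\xi_i\to\xi,\quad \ell_i\in L(\xi_i),\quad \ell_i\to\ell\quad\Longrightarrow\quad\ell\in L(\xi).
\end{equation}

\begin{lemma}\label{LemLines}
No line of $L(\xi)$ is finite, and $L(\xi)\cap L(\eta)=\emptyset$ when $\xi\ne\eta$.
\end{lemma}

\begin{proof}
Let $\ell$ be the limit of the axes of simple elements $c_i\to\xi$. Choose free splittings $T_i$ in which $c_i$ is elliptic. The axis of $c_i$ lies in $L^2(T_i)$. After rescaling and passing to a subsequence, $T_i$ converges to an arational tree $T$ representing $\xi$. So $\ell\in L^2(T)$ by Fact~\ref{FactDual}(1).

Two distinct vertex groups of $S$ generate a group that is neither peripheral nor cyclic, provided both are nontrivial. So $\ell$ is not finite, by Facts~\ref{FactDual}(2) and~\ref{FactArat}. Disjointness follows from Fact~\ref{FactDual}(3).
\end{proof}

\begin{lemma}\label{LemOverlap}
For $\xi\ne\eta$ there are neighborhoods $U,V$ of $\xi,\eta$ in $\FF\cup\partial\FF$ and a number $D$ such that the axes of simple elements $c\in U$ and $c'\in V$ share at most $D$ edges.
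\end{lemma}

\begin{proof}
Otherwise there are simple elements $c_i\to\xi$ and $c_i'\to\eta$ whose axes share longer and longer segments. After conjugating and passing to a subsequence, these segments are centered at a fixed edge and both sequences of axes converge. The two limits are equal, contrary to Lemma~\ref{LemLines}.
\end{proof}

\subsection{Lipschitz bounds}

Let $\mathcal B$ consist of one nontrivial element of each $G_j$ and the basis $t_1,\dots,t_r$ of $F_r$. Let $\C$ consist of the $t_j$ and all products of two distinct elements of $\mathcal B$. Since $(G,\F)$ is nonsporadic, each element of $\C$ is simple. A \emph{letter} is an element of some $G_j$ or one of the $t_j^{\pm1}$.

\begin{lemma}\label{LemCover}
Let $\Psi$ represent $\psi\in\Out(G,\F)$.
\begin{enumerate}
\item $\Lip(\psi)\le2\max_{c\in\C}\|\Psi(c)\|$.
\item If $g$ is a nonperipheral product of $m$ letters, then a fundamental domain of the axis of $\Psi(g)$ is covered by $(m+1)|\C|$ translates of axes of elements of $\Psi(\C)$.
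\end{enumerate}
\end{lemma}

\begin{proof}
Consider the characteristic sets of the elements of $\Psi(\mathcal B)$. These are the axes of the $\Psi(t_j)$ and the fixed vertices of the $\Psi(G_j)$. If two of them are disjoint, the bridge between them lies on the axis of the product, and its length is at most half the translation length of the product.

Let $\lambda$ be the maximum in (1). By Helly's theorem some point $x$ is within $\lambda/4$ of all the characteristic sets. Sending the central vertex of $S$ to $x$ defines a $\Psi$-equivariant map that proves (1).

Let $Y$ be the union of the characteristic sets and the bridges. It is connected, each of its edges lies on the axis of an element of $\Psi(\C)$, and it meets $\Psi(s)Y$ for each letter $s$. So $m+1$ translates of $Y$ cover a segment $[y,\Psi(g)y]$. This proves (2).
\end{proof}

\begin{proposition}\label{PropLip}
If $\psi_i\in\Out(G,\F)$ almost fixes $(\xi,\eta)$, then $\Lip(\psi_i)$ is bounded.
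\end{proposition}

\begin{proof}
Take $U,V,D$ from Lemma~\ref{LemOverlap}. By coboundedness there is an automorphism $\Theta$ that carries $o$ to within a uniform distance of a point as far as we like along a quasigeodesic ray from $o$ to $\xi$. The images of that ray under $\psi_i$ start in a bounded set, and their endpoints tend to $\xi$. We can therefore choose $\Theta$ so that $\psi_i\Theta(\C)\subset U$ for all large $i$. Likewise choose $\Theta'$ so that $\psi_i\Theta'(\C)\subset V$ for all large $i$.

Choose $m$ so that each element of $\Theta^{-1}\Theta'(\C)$ is a product of at most $m$ letters. Let $\Psi_i$ represent $\psi_i$. Applying Lemma~\ref{LemCover}(2) to $\Psi_i\Theta$ gives, for large $i$,
\[
\|\Psi_i\Theta'(c)\|\le(m+1)\,|\C|\,D\qquad(c\in\C).
\]
By Lemma~\ref{LemCover}(1), the Lipschitz constants of $\Psi_i\Theta'$ are bounded, and hence so are those of $\Psi_i$.
\end{proof}

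\begin{proposition}\label{PropGrowth}
Suppose $\Gamma<\Out(G,\F)$ fixes $\xi\ne\eta\in\partial\FF$, and $g\in G$ is loxodromic in the trees representing $\xi$ and $\eta$. Then there is $C$ such that $\Lip(\gamma)\le C\|\gamma(g)\|$ for all $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
Suppose $\|\gamma_i(g)\|/\Lip(\gamma_i)\to0$. Since $\|\gamma_i(g)\|\ge1$, we have $\Lip(\gamma_i)\to\infty$. By Proposition~\ref{PropLip}, $d(o,\gamma_io)\to\infty$. The orbit $\Gamma o$ stays near a quasigeodesic joining $\eta$ to $\xi$, so we may assume that $\gamma_i^{-1}o$ tends to one of these two points.

The tree $\gamma_i^{-1}o$ has length function $x\mapsto\|\gamma_i(x)\|$. After rescaling by factors $\mu_i$ and passing to a subsequence, these trees converge to an arational tree $T$ representing $\xi$ or $\eta$. By Lemma~\ref{LemCover}(1), $\mu_i\Lip(\gamma_i)$ is bounded. So $\|g\|_T=\lim\mu_i\|\gamma_i(g)\|=0$, a contradiction.
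\end{proof}

\subsection{Proof of Theorem B(1)}

Let $\psi_i$ almost fix $(\xi,\eta)$. By symmetry, and since the hypothesis passes to subsequences, it suffices to find a subsequence that fixes $\xi$.

\smallskip\textbf{Step 1: Uniform quasi-isometries.} The sequence $\psi_i^{-1}$ also almost fixes $(\xi,\eta)$. So Proposition~\ref{PropLip} gives uniformly Lipschitz maps $h_i,h_i'\colon S\to S$, equivariant for representatives $\Psi_i$ and $\Psi_i^{-1}$. A $G$-equivariant map $S\to S$ with bounded Lipschitz constant is uniformly close to the identity, because it sends the central vertex to a point near the axes of two given independent loxodromic elements. Hence the $h_i$ are uniform quasi-isometries, with a common cancellation constant $B$.

Thus if $\sigma=[x,y]$ is long enough, then for every $i$ the segment $[h_i(x),h_i(y)]$ contains an edge $e_i$ at distance greater than $B$ from both ends. This edge lies in the tightened $h_i$-image of every segment or line that contains $\sigma$.

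\smallskip\textbf{Step 2: A recurrent segment.} Choose $\ell\in L(\xi)$. By Lemma~\ref{LemLines} it contains an infinite ray, with end $\alpha$. Translate edges farther and farther along this ray back to a fixed edge. A subsequence of the resulting translates of $\ell$ converges to a line $\ell'\in L(\xi)$, which is again not finite.

Choose $\sigma\subset\ell'$ long enough for Step 1. Then the ray contains disjoint translates $g_0\sigma,g_1\sigma,\dots$, in this order. After composing $\Psi_i$ with inner automorphisms and passing to a subsequence, $e_i=e$ is independent of $i$.

For each $m$, the line $\Psi_i(\ell)$ contains the edge $\Psi_i(g_m)e$. These edges occur in order. To see this, choose $x_i\in\sigma$ mapping to the midpoint of $e$. For $l<m<n$ the segment $[g_lx_i,g_nx_i]$ contains $g_m\sigma$, so its tightened image contains $\Psi_i(g_m)e$.

\smallskip\textbf{Step 3: Stabilization.} Pass to a diagonal subsequence with the following two properties. For each $m$, the lines $\Psi_i(g_m^{-1}\ell)$, which all contain $e$, converge to a line $\ell_m$. For each $m,n$, the sequence $\Psi_i(g_m^{-1}g_n)$ either is eventually constant, in which case we write $m\sim n$, or eventually leaves every finite set. By \eqref{EqClosed}, $\ell_m\in L(\xi)$.

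The edge $\Psi_i(g_m^{-1}g_n)e$ lies on $\Psi_i(g_m^{-1}\ell)$, at a distance from $e$ bounded independently of $i$. If $\ell_m$ is infinite on the corresponding side of $e$, this edge takes only finitely many values. Since edge stabilizers are trivial, it then follows that $m\sim n$. As $\ell_m$ is not finite, for each $m$ we have either $m\sim n$ for all $n<m$, or $m\sim n$ for all $n>m$.

Hence there is $m_0$ such that $m_0\sim n$ for all $n>m_0$: if $0$ does not have this property, take any $m_0\not\sim0$. Discard the earlier indices, translate $\ell$ by $g_{m_0}^{-1}$, and replace $g_n$ by $g_{m_0}^{-1}g_n$. Now for each $n$ there is $u_n\in G$ such that $\Psi_i(g_n)=u_n$ for all sufficiently large $i$, depending on $n$.

\smallskip\textbf{Step 4: Finitely many equations suffice.} By Fact~\ref{FactNoeth}, all sufficiently large $i$ satisfy $\Psi_i(g_n)=u_n$ for every $n$ at once. For two such indices $i,j$, the automorphism $\Theta=\Psi_j^{-1}\Psi_i$ fixes every $g_n$, so it fixes $\alpha$. Thus $\ell$ and $\Theta(\ell)\in L(\psi_j^{-1}\psi_i\xi)$ share an infinite ray. A limit of translates along this ray lies in both $L(\xi)$ and $L(\psi_j^{-1}\psi_i\xi)$.

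By Lemma~\ref{LemLines}, $\psi_i\xi=\psi_j\xi$. Since $\psi_i\xi\to\xi$, the common value is $\xi$. This proves local rigidity.

\smallskip Finally, let $\phi$ be loxodromic with fixed pair $(\eta,\xi)$, and suppose $\psi_i(\eta,\xi)\to(\eta,\xi)$. For suitable integers $k_i$, the sequence $\psi_i\phi^{k_i}$ almost fixes this pair. So $\psi_i$ fixes it for large $i$, and $\phi$ is WWPD. \qed

\subsection{Proof of Theorem B(2)}

It suffices to prove the following general statement.

\begin{proposition}
Let a countable group $\Gamma$ have a nonelementary, locally rigid action on a $\delta$-hyperbolic graph $X$. Let $K$ be the kernel of its action on the limit set $\Lambda$. Then $\Gamma/K$ is acylindrically hyperbolic.
\end{proposition}

\begin{proof}
We first show that no $\gamma\notin K$ fixes pointwise a nonempty open set $O\subset\Lambda$. Suppose that one does. Given a nonempty open $U\subset\Lambda$, conjugate $\gamma$ by a high power of a loxodromic element with repeller in $O$ and attractor in $U$. This gives an element of $\Gamma-K$ that fixes $\Lambda-U$ pointwise.

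We may therefore choose inductively nonempty open sets $U_i\supset\overline{U_{i+1}}$ with diameters tending to $0$, and elements $\gamma_i$ fixing $\Lambda-U_i$, such that $\gamma_iU_{i+1}\cap U_{i+1}=\emptyset$. Arrange that $U_1$ misses two points $\eta,\eta'\in\Lambda$, and let $\xi$ be the point of $\bigcap U_i$. Then $\gamma_i$ fixes $\eta$ and $\eta'$, while $\xi\ne\gamma_i\xi\to\xi$. It moves a coarse center of the triple $(\eta,\eta',\xi)$ by a bounded amount, so it almost fixes $(\xi,\eta)$. This contradicts local rigidity.

By Baire's theorem, some $\xi\in\Lambda$ has stabilizer exactly $K$. Choose $\eta\in\Lambda-\{\xi\}$ and a quasigeodesic from $\eta$ to $\xi$ with constants depending only on $\delta$. For each $R$ there are points $x,y$ on it such that
\begin{equation}\label{EqK}
d(x,\psi x)\le R\ \text{ and }\ d(y,\psi y)\le R\quad\Longrightarrow\quad\psi\in K.
\end{equation}
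Otherwise, letting $x\to\eta$ and $y\to\xi$ gives a sequence in $\Gamma-K$ that almost fixes $(\xi,\eta)$, and so eventually fixes $\xi$.

Let $c$ be sufficiently large in terms of $\delta$, and take $x,y$ as above for $R=4c$. Choose a loxodromic $\phi\in\Gamma$ with fixed points so close to $\eta,\xi$ that, for large $N$, a geodesic $I$ from $\phi^{-N}o$ to $\phi^No$ passes within $c$ of $x$ and $y$.

Fix $r$ and take $N$ large. If $\psi$ moves both endpoints of $I$ by at most $r$, there is an integer $s(\psi)\in[-r,r]$ such that $d(\psi I(t),I(t+s(\psi)))\le c$ for the points $I(t)$ nearest to $x$ and $y$. If $s(\psi)=s(\psi')$, then $\psi^{-1}\psi'\in K$ by \eqref{EqK}. So these elements $\psi$ lie in finitely many cosets of $K$.

The group $K$ fixes three boundary points, so $Ko$ is bounded. Let $X'$ be a sufficiently large neighborhood of the union of all geodesics between points of $\Gamma o$. It is an invariant, quasi-isometrically embedded subgraph. Since $K$ is normal, its orbits in $X'$ have uniformly bounded diameter. Thus $X'/K$ is quasi-isometric to $X'$. The action of $\Gamma/K$ on it is nonelementary, and the image of $\phi$ is loxodromic and WPD.
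\end{proof}

\section{Proof of Theorem C}\label{SecC}

Write $A(x)$ for the axis in $S$ of a loxodromic element $x$. Almost acylindricity has two standard consequences (see \cite[Section 2]{GeH}). Two loxodromic elements have the same axis exactly when they have a common nontrivial power. And for some $\kappa'$, distinct axes $A(x)$ and $A(y)$ overlap in length at most $\kappa'(\|x\|+\|y\|)$.

It follows that $\Gamma$ acts transitively on $\Y=\{A(\gamma(g))\mid\gamma\in\Gamma\}$ by $\gamma A(x)=A(\gamma(x))$. It likewise acts on the ends of these axes. Let $\pi$ be the closest point projection to $A(g)$. For $X,Z\ne Y$ in $\Y$ define
\[
d_Y(X,Z)=\frac1{\|g\|}\,\sup\bigl\{\diam\pi(\gamma X\cup\gamma Z)\bigm|\gamma\in\Gamma,\ \gamma Y=A(g)\bigr\}.
\]
These functions are symmetric and $\Gamma$-invariant, and they satisfy the triangle inequality.

\smallskip\textbf{Persistence.} We first prove:
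\begin{itemize}
\item[$(*)$] Given $\gamma\in\Gamma$ and a segment $I\subset A(g)$ of length $n\|g\|$, with $n>2C$ an integer, there is a segment $I'\subset A(\gamma(g))$ of length $(n-2C)\|\gamma(g)\|$ with the following property. If a geodesic joining two ends of members of $\Y$ contains $I$, then the geodesic joining their $\gamma$-images contains $I'$.
\end{itemize}
Write $I=[p,g^np]$, and let $h$ be the given $\gamma$-equivariant map. The segment $[h(p),\gamma(g)^nh(p)]$ meets $A(\gamma(g))$ in length $n\|\gamma(g)\|$. Obtain $I'$ by removing $C\|\gamma(g)\|$ from each end of this intersection. Then $I\subset[a,b]$ implies $I'\subset[h(a),h(b)]$. Now let $a,b$ tend to the two ends along orbits of the corresponding loxodromic elements.

\smallskip\textbf{The projection axioms.} Suppose $X\ne A(g)$ overlaps $A(g)$ in length at least $n\|g\|$. Apply $(*)$ to an element $\gamma$ with $\gamma X=A(g)$. We get
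\[
(n-2C)\|\gamma(g)\|\le\kappa'(\|g\|+\|\gamma(g)\|),
\]
which bounds $n$ because $\|\gamma(g)\|\ge1$. So there is $\theta$ with $d_Y(X,X)\le\theta$ for all $X\ne Y$.

Next suppose $d_Y(X,Z)>2\theta+n$, for an integer $n\ge2C+1+\kappa$. For some $\gamma$ with $\gamma Y=A(g)$, all four geodesics from an end of $\gamma X$ to an end of $\gamma Z$ contain a common segment of $A(g)$ of length $n\|g\|$. Put $y=\gamma^{-1}(g)$, so that $Y=A(y)$. For any $\beta\in\Gamma$, apply $(*)$ to $\beta\gamma^{-1}$. It shows that $\beta X$ and $\beta Z$ are disjoint, and that the bridge between them meets $\beta Y$ in length at least
\[
(n-2C)\|\beta(y)\|\ge\|\beta(y)\|+\kappa.
\]

Taking $\beta=1$ shows that $d_Y(X,Z)$ is finite. It also shows that $y$ carries one length $\kappa$ subsegment of the bridge between $X$ and $Z$ to another. For given $X,Z$, only finitely many elements of $G$ do this, so there are only finitely many such $Y$. Taking any $\beta$ with $\beta X=A(g)$ shows that $\pi(\beta Z)\subset\pi(\beta Y)$, and so $d_X(Y,Z)\le\theta$.

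These are the axioms of Bestvina, Bromberg and Fujiwara. By \cite[Section 3]{BBF}, $\Y$ is the vertex set of a $\Gamma$-invariant quasi-tree $\mathcal P$, and there is a constant $M$ such that
\begin{itemize}
\item[$(**)$] if $d_Y(X,Z)>M$, then every geodesic of $\mathcal P$ from $X$ to $Z$ contains $Y$.
\end{itemize}

\textbf{A WPD element.} Let $K\triangleleft\Gamma$ be the subgroup that fixes each element of the orbit $\Gamma(g)\subset J(\Gamma)$. It acts trivially on $\mathcal P$. This orbit generates a nonelementary subgroup, so $J(K)$ is finite and $\Gamma/K$ is not virtually cyclic.

By Fact~\ref{FactNoeth}, $K$ is the pointwise stabilizer of a finite subset of $\Gamma(g)$. The stabilizer of an axis $A(x)\in\Y$ virtually fixes $x$, because an infinite order element of a virtually cyclic group has finitely many images under automorphisms of that group. We may therefore choose $g_1,\dots,g_m\in\Gamma(g)$ with distinct axes, $m\ge2$, whose common stabilizer contains $K$ with finite index. Put
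\[
w=g_1^N\cdots g_m^N,\qquad u_j=g_1^N\cdots g_{j-1}^N,\qquad y_j=u_jg_ju_j^{-1},\qquad Y_j=A(y_j).
\]
The $y_j$ generate the same subgroup as the $g_j$. So the common stabilizer of $Y_1,\dots,Y_m$ also contains $K$ with finite index.

For fixed $\gamma\in\Gamma$ and large $N$, ping-pong in $S$ shows that $\gamma(w)$ is loxodromic, and that its axis meets each $\gamma Y_j$ in a finite segment whose length tends to infinity with $N$. Apply this to elements $\gamma_j$ with $\gamma_j(g_j)=g$, noting that $\gamma_jY_j$ is a $J(\Gamma)$-translate of $A(g)$. Writing $X_n=w^nY_1$, we obtain $N$ and $n_0$ such that
\[
d_{Y_j}(X_{-n},X_{n'})>3M\qquad\text{for all $j$ and all }n,n'\ge n_0.
\]
By $(**)$, a geodesic from $X_{-n}$ to $X_n$ contains the distinct vertices $X_k$ for $|k|\le n-n_0$. So $\ad_w$ is loxodromic on $\mathcal P$.

Fix $r$, and take $n\ge n_0$ so large that every $Y_j$ is at distance greater than $r$ from $X_{\pm n}$. Suppose $\gamma$ moves both $X_{-n}$ and $X_n$ by at most $r$. A geodesic from $\gamma X_{\pm n}$ to $X_{\pm n}$ misses $\gamma Y_j$, so $d_{\gamma Y_j}(\gamma X_{\pm n},X_{\pm n})\le M$. By the triangle inequality, $d_{\gamma Y_j}(X_{-n},X_n)>M$.

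Thus each $\gamma Y_j$ is one of the finitely many vertices of a fixed geodesic from $X_{-n}$ to $X_n$. Hence these elements $\gamma$ lie in finitely many cosets of $K$. So $\ad_w$ is WPD for the action of $\Gamma/K$, and $\Gamma/K$ is acylindrically hyperbolic. \qed

\section{Proof of the Transfer Theorem}\label{SecTransfer}

Two elements of a group are \emph{commensurable} if they have conjugate nonzero powers. We use the following known results.

\begin{fact}\label{FactAH}
Let $Q$ act acylindrically and nonelementarily on a hyperbolic Cayley graph, with $K(Q)=1$, and let $P\ne1$ be a normal subgroup.
\begin{enumerate}
\item $P$ contains infinitely many pairwise noncommensurable loxodromic elements. If $\sigma\in\Aut(Q)$ is not inner, then some loxodromic $w\in P$ is not commensurable to $\sigma(w)$ \textup{(\cite[Theorem 7.1]{AMS}; see \cite[Section 2]{MSV})}.
\item $P$ contains a rank $2$ free subgroup that is hyperbolically embedded in $Q$ \textup{\cite{MS,AH}}. For such a subgroup $F$, the restriction $H^k_b(Q;\R)\to H^k_b(F;\R)$ is onto for all $k\ge2$ \textup{\cite[Corollary 1.2]{FPS}}.
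\item Let $w,v_1,\dots,v_s$ be pairwise noncommensurable loxodromic elements. For suitable $n\ge1$, the maximal elementary subgroups $E(v_j)$ embed in $Q/\langle\!\langle w^n\rangle\!\rangle$ as a hyperbolically embedded family, and each element of $\langle\!\langle w^n\rangle\!\rangle$ is loxodromic or conjugate into $\langle w^n\rangle$ \textup{(\cite[Theorem 3.16]{Hull} and \cite[Theorem 7.19]{DGO})}.
\end{enumerate}
\end{fact}

In (2), the free subgroup is obtained from random walks on a finitely generated nonelementary subgroup of $P$ that normalizes no nontrivial finite subgroup of $Q$. Such a subgroup of $P$ exists by \cite[Section 5]{Hull}.

By hypothesis, $\Gamma$ has a finite index normal subgroup $N$ for which the set
\[
\mathcal K=\{K\triangleleft N\mid N/K\text{ is acylindrically hyperbolic and }K(N/K)=1\}
\]
is nonempty. The normalizer $\Gamma_K$ of each $K\in\mathcal K$ contains $N$. Choose $K$ so that $[\Gamma_K:N]$ is least, and let $p\colon N\to Q=N/K$ be the quotient map. By \cite{Osin}, $Q$ has a Cayley graph as in Fact~\ref{FactAH}.

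Let $M$ be the intersection of the finitely many $\Gamma$-conjugates of $K$ other than $K$, with $M=N$ if there are none. No such conjugate is contained in $K$, because each element of $\Gamma$ has a power in $N$. Their images in $Q$ are therefore nontrivial normal subgroups. These have trivial centralizers, so their iterated commutator is nontrivial. It lies in $P=p(M)$, and hence $P\ne1$.

\smallskip\noindent\textbf{Claim:} \emph{$\Gamma_K$ acts on $Q$ by inner automorphisms.}

\smallskip Suppose $\sigma\in\Gamma_K$ does not. Choose loxodromic elements $w,v_1,v_2\in P$ such that $w,\sigma(w),v_1,v_2$ are pairwise noncommensurable. Apply Fact~\ref{FactAH}(3), including $v_3=\sigma(w)$ if that element is loxodromic.

The quotient $Q'=Q/\langle\!\langle w^n\rangle\!\rangle$ is acylindrically hyperbolic, since $E(v_1)$ is a proper infinite hyperbolically embedded subgroup. The images of $v_1$ and $\sigma(w)$ have infinite order. For elliptic $\sigma(w)$, this follows from the last clause of Fact~\ref{FactAH}(3).

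Let $K'\in\mathcal K$ be the kernel of $N\to Q'/K(Q')$. It contains $K$ but not $M$, so $K$ is the only conjugate of $K$ that it contains. Hence $\Gamma_{K'}<\Gamma_K$. In $N/K'$ the element $w$ has finite order and $\sigma(w)$ does not, so $\sigma\notin\Gamma_{K'}$. This contradicts the choice of $K$ and proves the claim.

\smallskip Lift the free subgroup given by Fact~\ref{FactAH}(2) isomorphically to $F<M$. Given $k\ge2$ and $\beta\in H^k_b(F;\R)$, choose $\alpha\in H^k_b(Q;\R)$ such that $p^*\alpha$ restricts to $\beta$. By the claim, $p^*\alpha$ is $\Gamma_K$-invariant. So the class
\[
\sum_{\Gamma_K\gamma\,\in\,\Gamma_K\backslash\Gamma}(p\circ\ad_\gamma)^*\alpha\ \in\ H^k_b(N;\R)
\]
is well defined and $\Gamma$-invariant. Since $N$ has finite index, it extends to a class on $\Gamma$. If $\gamma\notin\Gamma_K$, the kernel $\gamma^{-1}K\gamma$ of $p\circ\ad_\gamma$ contains $M$, so the corresponding term vanishes on $F$. The sum therefore restricts to $\beta$. \qed

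\end{document}
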